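\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage[colorlinks = true,linktoc = page]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}
\newtheorem{note}{Note}
\numberwithin{equation}{section}

\newcommand{\Symb}{\mathcal{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Leng}{\mathcal{L}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\neig}{\mathrm{N}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\hper}{h_{\mathrm{per}}}
\newcommand{\blank}{\mathbf{0}}

\title[The parallel pivot property]{The parallel pivot property and\\
a lower entropy factor theorem in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ and $Y$ be $\Z^2$ shifts of finite type, with $X$ block gluing, $Y$ strongly irreducible and $h(X) > h(Y)$. We prove that $Y$ is a factor of $X$ if and only if there is a sliding block code from $X$ into $Y$. In particular, a $\Z^2$ shift of finite type is a factor of a full shift if and only if it is strongly irreducible and has a fixed point. Earlier factor theorems asked the target to have a safe symbol or the finite extension property. Our main tool is a parallel form of interpolation by local moves, resembling the interpolation that R. Brice\~no (2014) derived from topological strong spatial mixing. We show that in the plane it is equivalent to strong irreducibility. We also show that, in contrast to dimension one, periodic points do not determine whether a code exists.
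\end{abstract}

\tableofcontents

\section{Introduction}

This paper has two aims. The first is to decide when a well mixing two-dimensional shift of finite type (SFT) is a factor of another one of larger entropy. The second, which serves the first, is to measure how far apart two points of such an SFT are when only local changes are allowed.

In dimension one the factor problem was solved by M. Boyle \cite{boyle}: between irreducible SFTs with $h(X) > h(Y)$, the only obstruction to a factor map comes from periodic points. For example, every mixing SFT with a fixed point is a factor of every full shift of larger entropy. In higher dimensions topological mixing is too weak for a statement of this kind \cite{bps}, and one works with uniform conditions such as \emph{block gluing} and \emph{strong irreducibility}. The second is unavoidable for the target if full shifts are allowed as domains, since all their factors are strongly irreducible.

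Progress has come from enlarging the class of targets. A. Johnson and K. Madden \cite{jm} and A. Desai \cite{desai} treated full shifts. M. Boyle, R. Pavlov and M. Schraudner \cite{bps} proved that a block gluing shift space factors onto every SFT of smaller entropy with a \emph{safe symbol}. R. Brice\~no, K. McGoff and R. Pavlov \cite{bmp} replaced the safe symbol by a fixed point together with the \emph{finite extension property (FEP)}, a generalization of the \emph{topological strong spatial mixing property (TSSM)} of \cite{briceno}. Under these hypotheses an admissible configuration can be completed by looking only near its boundary. Strong irreducibility merely says that a completion exists, and gives no local way of finding it. As far as we know, the problem for strongly irreducible SFT targets has remained open for every $d \geq 2$, even when $X$ is a full shift and $Y$ has a fixed point.

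Here we settle it for $d=2$. If $X$ is a block gluing $\Z^2$ SFT, $Y$ is a strongly irreducible $\Z^2$ SFT and $h(X) > h(Y)$, then $X$ factors onto $Y$ as soon as some sliding block code maps $X$ into $Y$ (Theorem \ref{main}). This condition is obviously necessary, and it is automatic when $Y$ has a fixed point. The statement has the same form as the $\Z^2$ embedding theorem of S. Lightwood \cite{lightwood}, where a given code is improved to an injective one.

Our main tool resembles an idea of Brice\~no \cite[Section 4.1]{briceno}. TSSM can do the work of a safe symbol because it lets us correct one site while keeping all the sites corrected before. He uses this to interpolate between two configurations by local moves, and he builds periodic points by treating one periodic class of blocks at a time. Combining the two arguments joins any two points by a \emph{bounded number of rounds} of simultaneous local moves. We call this the \emph{parallel pivot property}, and we show that it is all that a factor theorem needs from the target. The main work is to prove that in the plane it follows from strong irreducibility, although TSSM and the FEP do not. The reason is that the walls which gluing leaves behind form a finite group, so they can be cancelled against walls of bounded width.

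Some other ingredients have antecedents. The group of walls is in the spirit of the projective fundamental group of W. Geller and J. Propp \cite{gp} and the cocycles of K. Schmidt \cite{schmidt}; for recent rigidity results on cocycles over strongly irreducible shift spaces, see \cite{ct}. The pivot property is studied in \cite{cm}. Gluing by a local rule is the subject of L. Poirier and V. Salo \cite{ps}, whose contractible SFTs have the FEP. Our rounds of moves, by contrast, depend on the two points in a non-local way. The use of marked blocks to carry data follows \cite{bps,bmp}.

In short, we obtain:
\begin{enumerate}
\item the equivalence of strong irreducibility and the parallel pivot property for nearest-neighbour $\Z^2$ SFTs,
\item a necessary and sufficient condition for lower entropy factors, with a characterization of the $\Z^2$ SFTs that are factors of full shifts, and
\item an example where Boyle's condition on periodic points is not sufficient.
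\end{enumerate}

Section \ref{secDef} and Section \ref{secMix} fix notation and recall the mixing conditions. Section \ref{secPivot} introduces the parallel pivot property and derives it from TSSM. Section \ref{secPlane} derives it from strong irreducibility when $d=2$. Section \ref{secEx} contains the examples, and Section \ref{secFactor} the factor theorems.

For $d \geq 3$ our results cover nearest-neighbour targets with TSSM, but not all strongly irreducible ones. We say nothing about factors of equal entropy.

\section{Definitions and preliminaries}
\label{secDef}

Elements of $\Z^d$ are called \emph{sites}. Distances and diameters refer to the supremum norm, and $\neig_n(S)$ is the set of sites within distance $n$ of $S$. Two sites are \emph{adjacent}, and form an \emph{edge}, if they differ by $\pm e_i$ for some $i$. Connected components always refer to this adjacency. A \emph{box} is a product of finite intervals, and the \emph{frame of thickness $r$} of a box $Q$ is $Q \cap \neig_r(\Z^d \backslash Q)$.

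Let $\Symb$ be a finite alphabet. A \emph{configuration} on $S \subseteq \Z^d$ is an element of $\Symb^S$, a \emph{point} is a configuration on $\Z^d$, and $x(S)$ denotes a restriction. We write $\Sigma(x,y)$ for the set of sites where $x$ and $y$ differ. A \emph{shift space} is a non-empty closed subset $X \subseteq \Symb^{\Z^d}$ invariant under the shifts $(\sigma_v x)(v') = x(v+v')$. The elements of $\Leng_S(X) := \{x(S): x \in X\}$ are called \emph{admissible}. The shift space is an \emph{SFT} if it is defined by a finite list of forbidden finite configurations, and a \emph{nearest-neighbour (n.n.) SFT} if these can be taken on edges.

\subsection{Factors and entropy}

A \emph{sliding block code} $\phi: X \to Y$ is a shift-commuting map for which $\phi(x)(v)$ depends only on $x(\neig_r(v))$, for some \emph{radius} $r$. If $\phi$ is onto, then $Y$ is a \emph{factor} of $X$, and if it is bijective, the two are \emph{conjugate}. Every SFT is conjugate to a n.n. SFT.

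The \emph{topological entropy} $h(X)$ is the limit of $|Q|^{-1}\log|\Leng_Q(X)|$ over boxes $Q$ whose sides all tend to infinity. For $\mathbf{n} \in \N^d$, let $\Per_{\mathbf{n}}(X)$ be the set of points of $X$ fixed by $\sigma_{n_1e_1},\dots,\sigma_{n_de_d}$.

\begin{defn}
The \emph{periodic entropy} of $X$ is:
\begin{equation}
\hper(X) := \limsup_{\min_i n_i \to \infty} \frac{\log|\Per_{\mathbf{n}}(X)|}{n_1 \cdots n_d} \in \{-\infty\} \cup [0,h(X)].
\end{equation}
\end{defn}

Both entropies are conjugacy invariants. The model for our main result is the following.

\begin{thm}[\cite{boyle}]
\label{thmBoyle}
Let $X$ and $Y$ be irreducible $\Z$ SFTs with $h(X) > h(Y)$. Then $Y$ is a factor of $X$ if and only if, for every $n \geq 1$, $\Per_n(X) \neq \emptyset$ implies $\Per_n(Y) \neq \emptyset$.
\end{thm}

\section{Mixing properties}
\label{secMix}

\subsection{Topological mixing}

\begin{defn}
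A shift space $X$ is \emph{strongly irreducible with gap $g$} if, whenever $x,y \in X$ and $\dist(U,V) \geq g$, some point of $X$ agrees with $x$ on $U$ and with $y$ on $V$. It is \emph{block gluing with gap $g$} if this holds whenever $U$ and $V$ are boxes.
\end{defn}

By compactness, it does not matter whether $U$ and $V$ are required to be finite in the first definition. Both properties are conjugacy invariants, and strong irreducibility passes to factors.

\subsection{Combinatorial mixing}

\begin{defn}[\cite{briceno}]
A shift space $X$ satisfies \emph{TSSM with gap $g$} if, whenever $x,y \in X$ agree on $S$ and $\dist(U,V) \geq g$, some point of $X$ agrees with $x$ on $U \cup S$ and with $y$ on $S \cup V$.
\end{defn}

Again the sets may be infinite. TSSM implies strong irreducibility, and a shift space with TSSM is an SFT \cite{briceno}.

\begin{defn}[\cite{bmp}]
An SFT $X$ has the \emph{FEP} if there are a finite forbidden list defining $X$ and $g \in \N$ with the following property: a configuration on a finite set $S$ is admissible whenever it extends to a configuration on $\neig_g(S)$ that contains nothing from the list.
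\end{defn}

TSSM implies the FEP \cite{bmp}. The strongest earlier factor theorem that we know is the next one. We will only use it to deduce Corollary \ref{corFixed}.

\begin{thm}[\cite{bmp}]
\label{thmBMP}
Let $X$ be a block gluing $\Z^d$ shift space, and let $Y$ be a $\Z^d$ SFT with the FEP and a fixed point. If $h(X) > h(Y)$, then $Y$ is a factor of $X$.
\end{thm}

We also need a count of periodic points. The argument refines the usual proof that they exist in the plane (see \cite{lightwood,bps}).

\begin{prop}
\label{propPer}
If $X$ is a block gluing $\Z^2$ SFT, or a $\Z^d$ shift space with TSSM, then $\hper(X) = h(X)$. In particular, $X$ has a point with finite orbit.
\end{prop}

\begin{proof}
Under TSSM there is $g$ such that, for large $n$, each admissible configuration on $[1,n]^d$ extends to a point of period $n+g$ in every coordinate direction \cite[Section 4.1]{briceno}. This gives the claim.

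In the other case, assume that $X$ is n.n. with gap $g$, and let $\ell_n$ be the number of admissible configurations on an $n \times n$ box. By induction, any $k$ of them can be placed in a row, with period $n+g$, inside an admissible configuration on $[0,k(n+g)) \times [0,n)$. Glue this configuration to its translate by $(0,n+g)$. Rows $0$ and $n+g$ then coincide over the whole width, so we get a configuration on the cylinder $[0,k(n+g)) \times \Z/(n+g)\Z$ with no forbidden edge.

Let $M$ be the transfer matrix whose states are the allowed columns of this cylinder. We have found at least $\ell_n^k$ walks with $k(n+g)$ vertices, so the spectral radius of $M$ is at least $\ell_n^{1/(n+g)}$. Since $|\Per_{(m,n+g)}(X)| = \mathrm{tr}(M^m)$, the Perron--Frobenius theorem gives:
\begin{equation}
\limsup_{m \to \infty} \frac{\log|\Per_{(m,n+g)}(X)|}{m(n+g)} \geq \frac{\log \ell_n}{(n+g)^2}.
\end{equation}
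The right-hand side tends to $h(X)$.
\end{proof}

\section{The parallel pivot property}
\label{secPivot}

\begin{defn}
Let $Y$ be a n.n. SFT. An \emph{$R$-chain} is a sequence $(y^0,\dots,y^R)$ of points of $Y$ such that, for $1 \leq i \leq R$, every connected component of $\Sigma(y^{i-1},y^i)$ has diameter at most $R$. We say that $Y$ has the \emph{parallel pivot property} if, for some $R \in \N$, every two points of $Y$ are the ends of an $R$-chain.
\end{defn}

Chains can be reversed, and they can be padded by repeating a point. An $R$-chain followed by an $R'$-chain is an $(R+R')$-chain. Whether a sequence of points is an $R$-chain can be checked on the sets $\neig_{R+1}(v)$, $v \in \Z^d$.

A chain is useful because it can be followed in one region and ignored elsewhere, by a local rule. The rule does no harm even when the data it receives are not part of a chain.

\begin{lem}
\label{lemLocal}
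Let $Y$ be a n.n. SFT, $R \in \N$ and $\rho := (R+1)^2$. Consider $u \in Y$, $W \subseteq \Z^d$, and any sequence $\mathbf{w} = (w^0,\dots,w^R)$ of configurations on $W$ with $w^0 = u(W)$. Then there is an $R$-chain $(u^0,\dots,u^R)$ with $u^0 = u$ such that:
\begin{itemize}
\item[(a)] $u^R$ agrees with $u$ outside $W$,
\item[(b)] $u^R(v) = w^R(v)$ whenever $\neig_\rho(v) \subseteq W$ and $\mathbf{w}$ agrees with some $R$-chain on $\neig_\rho(v)$, and
\item[(c)] $u^R(v)$ is given by a translation-invariant rule that reads $u$, $W$ and $\mathbf{w}$ only in $\neig_{2\rho}(v)$.
\end{itemize}
\end{lem}

\begin{proof}
Call $v$ \emph{good} if $\neig_{R+1}(v) \subseteq W$ and $\mathbf{w}$ agrees with some $R$-chain on $\neig_{R+1}(v)$. The \emph{depth} of a site is its distance, possibly infinite, to the set of sites that are not good. At step $i$, select the components of $\Sigma(w^{i-1},w^i)$ that contain a site of depth greater than $i(R+1)$. Obtain $u^i$ from $u^{i-1}$ by writing $w^i$ on the selected components.

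We show by induction that $u^i \in Y$ and that $u^i = w^i$ at all sites of depth greater than $i(R+1)$. This is clear for $i=0$. Let $C$ be selected at step $i$ because of the site $v$. As $v$ is good, $C$ has diameter at most $R$. So every edge meeting $C$ lies in $\neig_{R+1}(v)$, and $w^i$ is allowed on it. The ends of such an edge have depth greater than $(i-1)(R+1)$, hence $u^{i-1} = w^{i-1}$ there. An end outside $C$ is not in $\Sigma(w^{i-1},w^i)$. Therefore $u^i = w^i$ on every edge meeting $C$. The edges that meet no selected component are unchanged, so $u^i \in Y$.

A site of depth greater than $i(R+1)$ either lies in a selected component or has $w^{i-1} = w^i$. In both cases $u^i = w^i$ there, which completes the induction.

The components of $\Sigma(u^{i-1},u^i)$ are the selected ones, so we have built an $R$-chain. Properties (a) and (c) are clear from the construction. A site as in (b) has depth greater than $R(R+1)$, and (b) follows.
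\end{proof}

The next proposition is the parallel version of the interpolation lemma in \cite[Section 4.1]{briceno}.

\begin{prop}
\label{propTSSM}
For n.n. $\Z^d$ SFTs,
\begin{equation}
\mbox{TSSM} \implies \mbox{Parallel pivot property} \implies \mbox{Strong irreducibility}.
\end{equation}
\end{prop}

\begin{proof}
Suppose that $Y$ satisfies TSSM with gap $g$, and let $y,y' \in Y$. Enumerate the cosets of $(2g+2)\Z^d$ as $A_1,\dots,A_R$. Put $y^0 := y$, and assume that $y^{i-1}$ agrees with $y'$ on $S := A_1 \cup \dots \cup A_{i-1}$. For each $v \in A_i$, TSSM gives a point that agrees with $y'$ on $S \cup \{v\}$ and with $y^{i-1}$ outside $\neig_g(v)$. The sets $\neig_g(v)$, $v \in A_i$, are at distance at least $2$ from each other. So all these changes can be made at once, and they define $y^i \in Y$. We get an $R$-chain ending at $y'$.

For the second implication, take $V \subseteq \Z^d$ and an $R$-chain from $y$ to $y'$. Apply Lemma \ref{lemLocal} to $u = y$ and the restriction of the chain to $W = \neig_\rho(V)$. The resulting point agrees with $y'$ on $V$ and with $y$ outside $\neig_\rho(V)$.
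\end{proof}

\section{Connections between mixing properties in the plane}
\label{secPlane}

We now prove that the second implication in Proposition \ref{propTSSM} is an equivalence when $d=2$. Until Theorem \ref{thmPivot}, $Y \subseteq \Symb^{\Z^2}$ is a n.n. SFT that is strongly irreducible with gap $2$ and contains a constant point $\blank$, with symbol $0$.

\subsection{The group of ribbons}

A point is \emph{carried by} a finite interval $I \subseteq \Z$ if it equals $0$ outside $I \times \Z$. We use two operations repeatedly. Both produce points of $Y$ because $Y$ is n.n.
\begin{itemize}
\item \emph{Superposition.} Points of $Y$ carried by intervals at mutual distance at least $2$ can be drawn together on one plane. We denote the result by a sum, which may be infinite.
\item \emph{Pasting.} If two points of $Y$ agree on a row, we can follow one of them below that row and the other above it.
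\end{itemize}

\begin{defn}
A \emph{ribbon} is a vertically periodic point of $Y$ carried by a finite interval. A \emph{transition} from a ribbon $a$ to a ribbon $b$ is a point of $Y$, carried by a finite interval, that agrees with $a$ on all sufficiently low rows and with $b$ on all sufficiently high rows. We write $a \to b$ if there is one, and $a \sim b$ if $a \to b$ and $b \to a$.
\end{defn}

A transition from $a$ to $b$ can be shifted vertically by any common period of $a$ and $b$. Hence transitions can be composed by pasting, without enlarging an interval that carries both. So $\sim$ is an equivalence relation, and $\to$ induces a partial order $\leq$ on the set $\mathcal{G}$ of classes $[a]$.

Let $\tau$ be the translation by one step to the right. It preserves the relation $\to$. Let $\mathcal{T}$ be the finite set of ribbons that are carried by $\{0\}$ and have a period at most $|\Symb|^2$.

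\begin{lem}
\label{lemThin}
If a ribbon $a$ is carried by a non-empty interval $[s+1,t-1]$, then $a \sim \tau^s l + \tau^t r$ for some $l,r \in \mathcal{T}$, through transitions carried by $[s,t]$. In particular, $\mathcal{G}$ is finite.
\end{lem}

\begin{proof}
Let $H := |\Symb|^2+1$. By strong irreducibility, there is $y \in Y$ that equals $0$ on $[s+1,t-1] \times [1,H]$ and agrees with $a$ outside $[s,t] \times [0,H+1]$. Rows $1,\dots,H$ of $y$ vanish outside the columns $s$ and $t$, so two of them, say $j<j'$, coincide. Repeating rows $j,\dots,j'-1$ periodically gives a ribbon $\tau^s l + \tau^t r$ with $l,r \in \mathcal{T}$. Pasting it with $y$ along row $j$, in either order, gives the two transitions.

Any finite family of ribbons is carried by a common interval, so it meets at most $|\mathcal{T}|^2$ classes.
\end{proof}

The map $\tau$ permutes $\mathcal{G}$. We fix $p \geq 1$ such that $\tau^p a \sim a$ for every ribbon $a$.

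\begin{lem}
\label{lemConf}
There is $D \in \N$ with the following property. If $a$ and $b$ are ribbons carried by $I$ and $a \to b$, then some transition from $a$ to $b$ is carried by $\neig_D(I)$.
\end{lem}

\begin{proof}
Choose $D_0$ such that, for each $r \in \mathcal{T}$, there are transitions in both directions between $r$ and $\tau^p r$ carried by $[-D_0,p+D_0]$. Fix a multiple $L$ of $p$ with $L \geq D_0+2$. There are finitely many ribbons $l + \tau^L r$ with $l,r \in \mathcal{T}$. Choose $D_1$ such that, whenever there is a transition from one of them to another, there is one carried by $[-D_1,D_1]$.

Let $s := \min I - 1$, and let $t$ be the least integer greater than $\max I$ in $s+L+p\{0,1,2,\dots\}$. By Lemma \ref{lemThin}, $a \sim \tau^s l + \tau^t r$. Now move $r$ to the left in steps of $p$, from position $t$ to position $s+L$. The transitions involved are carried by $[s+2,t+D_0]$, so they can be superposed with $\tau^s l$. Thus $a \sim \tau^s(l + \tau^L r)$ through transitions carried by $[s,t+D_0]$.

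In the same way, $b \sim \tau^s(l' + \tau^L r')$ with $l',r' \in \mathcal{T}$. Since $a \to b$, there is a transition from $\tau^s(l + \tau^L r)$ to $\tau^s(l' + \tau^L r')$ carried by $[s-D_1,s+D_1]$. Composing the three transitions proves the lemma with $D = L+D_0+D_1+1$.
\end{proof}

We write $a \ll b$ if $a$ and $b$ are carried by intervals $I$ and $J$ with $\min J - \max I \geq D+2$.

\begin{prop}
\label{propGroup}
The rule $[a][b] := [a+b]$, for $a \ll b$, makes $\mathcal{G}$ a finite group with identity $[\blank]$. Moreover, $a \to b$ implies $a \sim b$.
\end{prop}

\begin{proof}
Let $a \ll b$. By Lemma \ref{lemConf}, there are transitions between $b$ and $\tau^p b$ that can be superposed with $a$. Iterating, $a+b \sim a + \tau^{kp}b$ for every $k \geq 0$. Suppose also that $a' \ll b'$, $a \to a'$ and $b \to b'$. For large $k$, the transition from $a$ to $a'$ can be superposed with the translate by $kp$ of the one from $b$ to $b'$. Hence:
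\begin{equation}
a+b \sim a+\tau^{kp}b \to a'+\tau^{kp}b' \sim a'+b'.
\end{equation}
As $\tau^p$ fixes all classes, any classes have representatives that are as far apart as we wish. So the product is well defined and monotone for $\leq$. It is associative, because $[a+b+c]$ computes both bracketings when $a \ll b$ and $b \ll c$. Its identity is $1 := [\blank]$.

Next, let $a$ be a ribbon of period $q$ carried by $I$. Write $\neig_{D+1}(I) = [s+1,t-1]$ and $H := q|\Symb|^2+1$. Take $y \in Y$ that agrees with $a$ on $[s+1,t-1] \times [1,H]$ and equals $0$ outside $[s,t] \times [0,H+1]$. Two of the rows $1,\dots,H$ of $y$ coincide and have heights congruent modulo $q$. Repeating the part between them gives a ribbon $l+a+r$, where $l$ is carried by $\{s\}$ and $r$ by $\{t\}$. Pasting with $y$ shows that $l+a+r \sim \blank$. Since $l \ll a$ and $a \ll r$, we get $[l][a][r] = 1$. In a finite monoid one-sided inverses are two-sided, so $[a]$ is invertible.

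Finally, if $a \to b$, then $\gamma := [a]^{-1}[b]$ satisfies $1 \leq \gamma$. By monotonicity, $1 \leq \gamma \leq \gamma^2 \leq \dots \leq \gamma^{|\mathcal{G}|} = 1$, and so $\gamma = 1$.
\end{proof}

\subsection{From ribbons to chains}

A chain is \emph{carried by} $I$ if all its points are. The superposition of $R$-chains carried by intervals at mutual distance at least $2$ is an $R$-chain.

\begin{lem}
\label{lemStrip}
Let $I$ be a finite interval.
\begin{itemize}
\item[(a)] There are $P$ and $R$, depending only on $|I|$, such that each $y \in Y$ carried by $I$ is joined to a ribbon of period $P$ carried by $I$, through an $R$-chain carried by $\neig_D(I)$.
\item[(b)] Two equivalent ribbons carried by $I$ are joined by a chain carried by $\neig_D(I)$.
\end{itemize}
\end{lem}

\begin{proof}
The points of $Y$ carried by $I$ are the bi-infinite walks in a finite directed graph, whose vertices are the allowed rows that vanish outside $I$. Let $K$ be the number of vertices. Some power of the Boolean adjacency matrix is idempotent. So there is $P$ such that any walk whose length is a positive multiple of $P$ can be replaced by a walk of length $P$ with the same ends.

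There are finitely many ribbons of period $P$ carried by $I$. For each ordered pair of equivalent ones, fix a transition carried by $\neig_D(I)$. Let $h$ be a positive multiple of $P$ such that each of these transitions agrees with its source on the rows $\leq -h$ and with its target on the rows $\geq h$. Let $H$ be a multiple of $2P$ with $H \geq (K+2)P + 4h$.

Given $y$ and $j \in \Z$, two of the rows of $y$ at heights $jH+P, jH+2P, \dots, (j+1)H-P$ coincide. Call this common row $\xi$. There are walks of length $P$ from row $jH$ of $y$ to $\xi$, from $\xi$ to itself, and from $\xi$ to row $(j+1)H$ of $y$. Using them, we build $y' \in Y$ that agrees with $y$ on the rows $H\Z$ and, for each $j$, with a ribbon $a_j$ of period $P$ on the rows from $jH+P$ to $(j+1)H-P$. Pasting with $y'$ shows that $a_j \to a_{j+1}$. By Proposition \ref{propGroup}, all the $a_j$ are equivalent to $b := a_0$.

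Let $m_j := jH+H/2$. On the rows from $m_j-2h$ to $m_j$, replace $y'$ by the fixed transition from $a_j$ to $b$, shifted by $m_j-h$. On the rows from $m_j$ to $m_j+2h$, use the one from $b$ to $a_j$, shifted by $m_j+h$. The resulting point $y'' \in Y$ is carried by $\neig_D(I)$. It agrees with $y$ on the rows $H\Z$ and with $b$ on the rows $H\Z+H/2$. So the components of $\Sigma(y,y'')$ and of $\Sigma(y'',b)$ have diameter at most $H+|I|+2D$. This proves (a).

For (b), let $a \sim b$. Take $P$ to be a common period, choose $h$ and $H$ accordingly, and repeat the last paragraph with $y = y' = a_j = a$.
\end{proof}

A ribbon of non-trivial class cannot be erased inside a strip. The next result erases infinitely many parallel ribbons at once, by letting each of them borrow from the gaps on its two sides.

\begin{prop}
\label{propStack}
There is $G \in \N$ such that, for every $N \in \N$, there is $R \in \N$ with the following property. Every $y \in Y$ that vanishes on the columns $N\Z+[-G,G]$ is joined to $\blank$ by an $R$-chain.
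\end{prop}

\begin{proof}
Choose a ribbon $r_\gamma$ in each class $\gamma \in \mathcal{G}$, all carried by some interval $[-w,w]$. Let $m \geq w+D+2$ be a multiple of $p$, and put $G := m+w+D+1$. After replacing $N$ by a multiple, we may assume that $p$ divides $N$ and that $N > 2G+2$.

The point $y$ is a superposition of points carried by the intervals $I_i := [iN+G+1,(i+1)N-G-1]$, $i \in \Z$. Applying Lemma \ref{lemStrip}(a) to all of them at once, we join $y$ to $\sum_i b_i$, where $b_i$ is a ribbon of period $P$ carried by $I_i$. Define $\gamma_i \in \mathcal{G}$, for $i \in \Z$, by $\gamma_0 = 1$ and $\gamma_{i+1} = \gamma_i[b_i]$. Set:
\begin{equation}
c_i^- := \tau^{iN-m} r_{\gamma_i^{-1}}, \qquad c_i^+ := \tau^{iN+m} r_{\gamma_i}.
\end{equation}
By the choice of $m$ and $G$, we have $c_i^- \ll c_i^+$, $c_i^+ \ll b_i$ and $b_i \ll c_{i+1}^-$. Therefore:
\begin{equation}
[c_i^- + c_i^+] = \gamma_i^{-1}\gamma_i = 1, \qquad [c_i^+ + b_i + c_{i+1}^-] = \gamma_i[b_i]\gamma_{i+1}^{-1} = 1.
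\end{equation}

By the first identity and Lemma \ref{lemStrip}(b), there is a chain from $\blank$ to $c_i^- + c_i^+$ carried by $[iN-G+1,iN+G-1]$. These intervals are at distance at least $2$ from each other and from every $I_j$. So we can join $\sum_i b_i$ to:
\begin{equation}
\sum_i (c_i^- + c_i^+ + b_i) = \sum_i (c_i^+ + b_i + c_{i+1}^-).
\end{equation}
By the second identity, there is a chain from $c_i^+ + b_i + c_{i+1}^-$ to $\blank$ carried by $[iN+2,(i+1)N-2]$. Superposing these chains, we reach $\blank$.

Up to horizontal translation, Lemma \ref{lemStrip}(b) was applied to ribbons from a finite set that depends only on $N$. Thus $R$ can be chosen independently of $i$ and $y$.
\end{proof}

\begin{thm}
\label{thmPivot}
A n.n. $\Z^2$ SFT has the parallel pivot property if and only if it is strongly irreducible.
\end{thm}

\begin{proof}
One direction is in Proposition \ref{propTSSM}. For the other, Proposition \ref{propPer} gives a point of period $L$ in both directions, and we may take $L$ larger than the gap. Regard the $L \times L$ blocks of a fixed grid as symbols. This yields a n.n. SFT that is strongly irreducible with gap $2$ and has a constant point. An $R$-chain for the new SFT gives an $L(R+1)$-chain for the old one. So we may work under the standing assumptions of this section, and it is enough to join every $y \in Y$ to $\blank$ by a chain of bounded size.

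Let $G$ be large enough for Proposition \ref{propStack} and for its version with rows and columns exchanged. Put $N := 2G+4$, and let $R_0$ be given by Proposition \ref{propStack} for this $N$. Define:
\begin{equation}
K := |\Symb|^3, \qquad T := K+G+(R_0+1)^2, \qquad N' := 2T+4.
\end{equation}

Consider the boxes $(iN,jN') + [-G,G] \times [-T,T]$, for $i,j \in \Z$. By strong irreducibility, there is $y' \in Y$ that vanishes on all of them and agrees with $y$ outside their $1$-neighbourhoods. These neighbourhoods are at distance at least $2$ from each other, so the components of $\Sigma(y,y')$ have bounded diameter.

Fix $j$ and look at the rows within distance $T$ of row $jN'$. There, $y'$ vanishes except on strips of three columns between consecutive boxes. In each strip, two of the lowest $K+1$ rows coincide, and so do two of the highest $K+1$ rows. Continuing periodically downwards and upwards, and superposing over the strips, we get $s_j \in Y$ that vanishes on the columns $N\Z+[-G,G]$ and agrees with $y'$ on:
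\begin{equation}
W_j := \Z \times [jN'-T+K, jN'+T-K].
\end{equation}
By Proposition \ref{propStack}, there is an $R_0$-chain from $s_j$ to $\blank$. Restrict it to $W_j$, and apply Lemma \ref{lemLocal} to $u = y'$ and $W = \bigcup_j W_j$. By the choice of $T$, we obtain an $R_0$-chain from $y'$ to a point $y''$ that vanishes on the rows $N'\Z+[-G,G]$.

Finally, Proposition \ref{propStack} with rows and columns exchanged joins $y''$ to $\blank$. None of the constants depends on $y$.
\end{proof}

\section{Examples}
\label{examples}
\label{secEx}

Our examples are lattice gauge fields with prescribed flux. For $q \geq 2$ and $f \in \Z/q\Z$, let $F_{q,f}$ be the $\Z^2$ SFT of all $x = (x_1,x_2): \Z^2 \to (\Z/q\Z)^2$ such that:
\begin{equation}
x_1(v) + x_2(v+e_1) - x_1(v+e_2) - x_2(v) = f, \mbox{ for all } v \in \Z^2.
\end{equation}
The left-hand side is the \emph{flux} of $x$ at $v$. Any two points of $F_{q,f}$ differ by a gradient $\nabla\theta$, where $(\nabla\theta)_i(v) = \theta(v+e_i)-\theta(v)$. It follows that $h(F_{q,f}) = \log q$. Replacing $\theta$ by $0$ outside $\neig_1(U)$ shows that $F_{q,f}$ is strongly irreducible with gap $3$.

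\subsection{Strongly irreducible SFTs without the FEP}

\begin{prop}
No $F_{q,f}$ has the FEP. In particular, none satisfies TSSM.
\end{prop}

\begin{proof}
Take $x \in F_{q,f}$ and add $1$ to $x_2$ on the ray $\{(i,0): i \geq 1\}$. The resulting field $x'$ has the wrong flux at the origin only. Fix a finite forbidden list and $g$, and let $S$ be the frame of thickness $1$ of a very large square centred at the origin. Using the opposite ray if necessary, every small part of $x'(\neig_g(S))$ extends to a point of $F_{q,f}$. So $x'(\neig_g(S))$ contains nothing from the list. However, $x'(S)$ determines the total flux inside the square, and this total is wrong. So $x'(S)$ is not admissible.
\end{proof}

\subsection{Periodic points do not detect factors}

The next result shows that the literal analogue of Theorem \ref{thmBoyle} is false, even among strongly irreducible SFTs.

\begin{prop}
\label{propNoCode}
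Let $X = F_{4,2}$ and $Y = F_{2,1}$. Then $h(X) > h(Y)$, and a subgroup of $\Z^2$ fixes a point of $X$ if and only if it fixes a point of $Y$. However, there is no sliding block code from $X$ to $Y$.
\end{prop}

\begin{proof}
A subgroup $\Gamma$ fixes a point of $F_{q,f}$ exactly when the constant $2$-cochain $f$ is a coboundary on the square complex $\mathbb{R}^2/\Gamma$. This holds if and only if $\Gamma$ has infinite index or $f \cdot [\Z^2:\Gamma] = 0$. For both $X$ and $Y$, it means that the index is infinite or even.

Suppose that $\phi: X \to Y$ has radius $r$. Take $m$ even and $n$ odd, both larger than $4r+4$, and regard points of $\Per_{(m,n)}(X) \neq \emptyset$ as fields on the $m \times n$ torus. Define:
\begin{equation}
\beta(x) := \sum_{j=0}^{n-1} \phi(x)_2(0,j) \in \Z/2\Z.
\end{equation}
By the flux condition in $Y$, the corresponding sums in consecutive columns differ by $n = 1$. Hence $\beta(\sigma_{e_1}x) = \beta(x)+1$. Also, $\beta$ can be read from any column. So it does not change when we add to $x$ the gradient of a function supported at one site, and therefore when we add any gradient on the torus.

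Let $s_j$ be the field whose second coordinate is $1$ on row $j$, all other values being $0$. It has zero flux, and $s_j - s_0$ is a gradient. Take $j = 2r+1$. No term in the definition of $\beta$ sees both row $0$ and row $j$, so modulo $2$:
\begin{equation}
\beta(x+2s_0) = \beta(x+s_0+s_j) = \beta(x+s_0) + \beta(x+s_j) - \beta(x) = \beta(x).
\end{equation}
The field $\sigma_{e_1}x - x$ has zero flux. Its first coordinate sums to $0$ along each row, and its second sums to $2n = 2$ along each column. Thus it equals $2s_0$ plus a gradient. We conclude that $\beta(\sigma_{e_1}x) = \beta(x)$, a contradiction.
\end{proof}

\section{Factor theorems}
\label{secFactor}

\subsection{Marked blocks}

Given a box $Q = \prod_i [0,n_i)$, its \emph{cells} are its translates by the lattice $\Lambda_Q := \prod_i n_i\Z$. If $\mathcal{W} \subseteq \Symb^Q$, an \emph{arrangement} of $\mathcal{W}$ is a point whose restriction to every cell is a translate of an element of $\mathcal{W}$. We write $kQ := \prod_i [0,kn_i)$. The following marker construction is of a standard kind.

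\begin{lem}
\label{lemMarker}
Let $\mathcal{W} \subseteq \Symb^Q$ and $0 < \eta < |Q|^{-1}\log|\mathcal{W}|$. For arbitrarily large $k$, there is $\mathcal{V} \subseteq \Symb^{kQ}$ such that:
\begin{itemize}
\item[(a)] $|\mathcal{V}| \geq e^{\eta|kQ|}$,
\item[(b)] every arrangement of $\mathcal{V}$ is an arrangement of $\mathcal{W}$, and
\item[(c)] in an arrangement of $\mathcal{V}$, elements of $\mathcal{V}$ occur only on the cells of $kQ$.
\end{itemize}
\end{lem}

\begin{proof}
Fix distinct $w_0,w_1 \in \mathcal{W}$, and index the cells of $Q$ by $\Z^d$. Let $t \geq 2$ and $s := 10t$, and let $k > 6s$ be a multiple of $t$. The \emph{marker} is the cube of $(2s+1)^d$ cells that holds $w_1$ in its central cell and $w_0$ in all the others. Let $\mathcal{V}$ consist of all ways of filling the $k^d$ cells in $kQ$ with elements of $\mathcal{W}$, subject to two conditions:
\begin{itemize}
\item a fixed cube of cells in $kQ$ holds the marker, and
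\item whenever $j \in t\Z^d$ and the cells $j$ and $j+e_1$ both lie outside that cube, they hold $w_0$ and $w_1$, respectively.
\end{itemize}
The fraction of prescribed cells is at most $2t^{-d} + (2s+1)^dk^{-d}$. So (a) holds if $t$, and then $k$, is large. Property (b) is clear.

For (c), we show that in an arrangement $x$ of $\mathcal{V}$ the marker occurs only at the prescribed places. In this proof we rescale the axes so that cells are unit cubes. Call a site $v$ a \emph{defect} of a region if $v$ and $v+n_1e_1$ both lie in the region and $x$ differs at them. The defects of an occurrence of the marker form a non-empty finite set in its central cell and the preceding one. This set is the same for all occurrences, up to the translation between them.

Consider an occurrence with centre $c'$, and let $c$ be a nearest centre of a prescribed marker. If $c$ and $c'$ are at distance at most $s-1$, then the defects of the marker at $c$ are also defects of the one at $c'$. Two translates of a non-empty finite set are nested only if the translation is trivial, so $c' = c$.

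Otherwise, $c'_i - c_i > s-1$ for some $i$, or the same holds with the opposite sign, which is symmetric. The cube of side $4t$ centred at $c'+5te_i$ lies in the occurrence, at distance $3t$ from $c'$. It misses the marker at $c$. It misses the other prescribed markers too, as their centres are at distance at least $k/2 > 3s$ from $c'$. So it contains a prescribed pair $w_0,w_1$. This gives a defect of the occurrence far from $c'$, which is impossible.
\end{proof}

\subsection{Improving a code to a factor map}

\begin{thm}
\label{thmGeneral}
Let $X$ be a $\Z^d$ SFT, and let $Y$ be a n.n. $\Z^d$ SFT with the parallel pivot property. If $\hper(X) > h(Y)$ and there is a sliding block code $\phi: X \to Y$, then $Y$ is a factor of $X$.
\end{thm}

\begin{proof}
We may assume that $X$ is n.n. Let $r$ be a radius for $\phi$, let $R$ be a constant for the parallel pivot property, and fix $\eta$ with $h(Y) < \eta < \hper(X)$.

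\medskip
\noindent
{\bf Step 1: Blocks in $X$.} The frame of thickness $r+1$ is a vanishing fraction of a box whose sides grow. By the pigeonhole principle, there are a box $Q = \prod_i[0,n_i)$ and a set $\mathcal{W}$ of more than $e^{\eta|Q|}$ restrictions to $Q$ of points of $\Per_{\mathbf{n}}(X)$, all equal on that frame. Every arrangement of $\mathcal{W}$ lies in $X$, because $X$ is n.n.

Let $z \in Y$ be the image under $\phi$ of one $\Lambda_Q$-periodic arrangement of $\mathcal{W}$. If $v$ is in the outermost layer of a cell, then $\neig_r(v)$ is covered by frames of cells. So the image of any arrangement of $\mathcal{W}$ agrees with $z$ on the outermost layer of every cell.

Take $k$ large and $\mathcal{V}$ as in Lemma \ref{lemMarker}, and write $Q^* := kQ$ and $\Lambda^* := \Lambda_{Q^*}$.

\medskip
\noindent
{\bf Step 2: Blocks of chains.} Let $F$ be the frame of thickness $2R+2$ of $Q^*$. Consider the $R$-chains $(y^0,\dots,y^R)$ with $y^0 = z$. Say that two of them have the same \emph{type} if they agree on $F$ and their last points agree on $Q^*$. Choose one chain of each type, and let $\mathcal{B}$ be the set of their restrictions to $Q^*$. If $\Symb_Y$ is the alphabet of $Y$, then for large $k$:
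\begin{equation}
|\mathcal{B}| \leq |\Leng_{Q^*}(Y)| \cdot |\Symb_Y|^{(R+1)|F|} \leq e^{\eta|Q^*|} \leq |\mathcal{V}|.
\end{equation}
So we can fix a surjection $\pi: \mathcal{V} \to \mathcal{B}$.

We claim that every $y \in Y$ is the last point of an $R$-chain that starts at $z$ and is an arrangement of $\mathcal{B}$. Take any $R$-chain from $z$ to $y$. Since $z$ is $\Lambda^*$-periodic, on each cell of $Q^*$ we can replace the chain by the element of $\mathcal{B}$ of the same type. This changes neither end point, nor any frame. A set $\neig_{R+1}(v)$ is either covered by frames or contained in one cell. In both cases the new sequence agrees on it with an $R$-chain, and the claim follows.

\medskip
\noindent
{\bf Step 3: The new code.} Given $x \in X$, call a box $v+Q^*$ \emph{active} if $x$ holds an element of $\mathcal{V}$ on it and on each of the $3^d-1$ boxes around it in the grid $v+\Lambda^*$. If $v'+Q^*$ meets $v+Q^*$, it is contained in the union of those $3^d$ boxes. By Lemma \ref{lemMarker}(c), distinct active boxes are therefore disjoint. Let $W$ be their union.

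Define a point $u$ that equals $\phi(x)$ outside $W$ and, on each active box, the corresponding translate of $z(Q^*)$. By Step 1, $u$ agrees with $\phi(x)$ on the outermost layer of each active box. So on any edge, $u$ agrees either with $\phi(x)$ or with a translate of $z$. Hence $u \in Y$.

On each active box, apply $\pi$ to the element of $\mathcal{V}$ that it holds. This defines a sequence $\mathbf{w} = (w^0,\dots,w^R)$ on $W$ with $w^0 = u(W)$. Let $\Phi(x) := u^R \in Y$ be the point given by Lemma \ref{lemLocal}. All the steps are local and commute with translations, so $\Phi: X \to Y$ is a sliding block code.

\medskip
\noindent
{\bf Step 4: Surjectivity.} Given $y \in Y$, take the chain from the claim in Step 2. Lift it through $\pi$, cell by cell, to an arrangement $x \in X$ of $\mathcal{V}$. The active boxes of $x$ are exactly the cells of $Q^*$. So $W = \Z^d$, $u = z$, and $\mathbf{w}$ is the given chain. By Lemma \ref{lemLocal}(b), $\Phi(x) = y$.
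\end{proof}

We can now state the main result.

\begin{thm}
\label{main}
Let $X$ be a block gluing $\Z^2$ SFT and $Y$ a strongly irreducible $\Z^2$ SFT, with $h(X) > h(Y)$. Then $Y$ is a factor of $X$ if and only if there is a sliding block code from $X$ to $Y$.
\end{thm}

\begin{proof}
A factor map is a sliding block code. Conversely, we may assume that $Y$ is n.n. Then $Y$ has the parallel pivot property by Theorem \ref{thmPivot}, and $\hper(X) = h(X)$ by Proposition \ref{propPer}. Apply Theorem \ref{thmGeneral}.
\end{proof}

\begin{rem}
Block gluing was only used to count periodic points. The conclusion holds for every $\Z^2$ SFT $X$ with $\hper(X) > h(Y)$.
\end{rem}

\begin{cor}
\label{corFull}
A $\Z^2$ SFT $Y$ is a factor of a full shift if and only if it is strongly irreducible and has a fixed point. In that case, it is a factor of every full shift of entropy greater than $h(Y)$.
\end{cor}

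\begin{proof}
Both properties pass from a full shift to its factors. Conversely, the constant map to a fixed point is a sliding block code, so Theorem \ref{main} applies.
\end{proof}

The next corollary removes the FEP from Theorem \ref{thmBMP} when $d=2$, leaving only strong irreducibility. Here $X$ need not be of finite type.

\begin{cor}
\label{corFixed}
Let $Y$ be a strongly irreducible $\Z^2$ SFT with a fixed point. Then $Y$ is a factor of SFTs with TSSM whose entropies are arbitrarily close to $h(Y)$. It is also a factor of every block gluing $\Z^2$ shift space $X$ with $h(X) > h(Y)$.
\end{cor}

\begin{proof}
Let $Z$ be the SFT on $\{0,1,\dots,q\}$ in which any two sites with non-zero symbols are at distance at least $n$. Filling with zeros shows that $Z$ satisfies TSSM, and it has a fixed point. Moreover:
\begin{equation}
n^{-2}\log q \leq h(Z) \leq n^{-2}\log(1+qn^2).
\end{equation}
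So $h(Z)$ can be placed in any given open subinterval of $(h(Y),\infty)$. Then $Z$ factors onto $Y$ by Theorem \ref{main}. If also $h(Z) < h(X)$, then $X$ factors onto $Z$ by Theorem \ref{thmBMP}.
\end{proof}

In higher dimensions we obtain a factor theorem that needs no fixed point, by combining Proposition \ref{propPer}, Proposition \ref{propTSSM} and Theorem \ref{thmGeneral}.

\begin{cor}
Let $X$ and $Y$ be $\Z^d$ SFTs with TSSM, where $Y$ is n.n. and $h(X) > h(Y)$. Then $Y$ is a factor of $X$ if and only if there is a sliding block code from $X$ to $Y$.
\end{cor}

\begin{note}
We do not know whether Theorem \ref{thmPivot} holds for $d \geq 3$. The proof uses that a wall of bounded thickness in the plane is a walk in a finite graph. In $\Z^3$ such a wall is a point of a $\Z^2$ SFT, and the pigeonhole argument in Lemma \ref{lemThin} is no longer available.
\end{note}

\end{document}
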